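\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\sgn}{\operatorname{sign}}

\begin{document}

\title[Analytic integrals]{Analytic integrals of Hamiltonian systems with one and a half degrees of freedom}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the analogue of Birkhoff's conjecture for the Hamiltonian $H=p^2/2+u(t,x)$ with a doubly periodic potential. It says that $H$ is integrable only when $u$ is a traveling wave. We prove this for proper real-analytic first integrals with non-degenerate critical points. The potential need not be small, and the integral need not be polynomial in the momentum. The proof continues the invariant tori to complex values of the momentum. We also show that the result is sharp: the conjecture fails for degenerate analytic integrals, and for non-degenerate smooth ones. The examples are periodic solutions of the Benney chain.
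\end{abstract}

\maketitle

\section{Motivation and the results}

The Benney chain \cite{benney}
$$
A^k_t+A^{k+1}_x+kA^{k-1}A^0_x=0,\qquad k\ge0,
$$
has a mechanical meaning. With $u=A^0$, it says that the series $p+\sum A^kp^{-k-1}$ solves
\begin{equation}\label{cons}
F_t+pF_x-u_xF_p=0.
\end{equation}
This is the equation for first integrals of the Hamiltonian $H=p^2/2+u(t,x)$. Locally, reductions of the chain provide many integrable potentials \cite{GT,PT}. We are concerned with the global problem, in which $u$ and $F$ are $1$-periodic in $t$ and $x$. The phase space is then $\T^2\times\R$.

We call $u$ a \emph{traveling wave} if
$$
u=V(x-ct)+g(t).
$$
Such a potential has the integral $(p-c)^2/2+V(x-ct)$. Bialy \cite{B2} stated, as the analogue of Birkhoff's conjecture on billiards, that no other potential is integrable. A version of the problem is Question 3 in \cite{open}.

Earlier results are of two kinds. If the whole phase space is foliated by invariant graphs, then $u_x=0$ \cite{BP}. This hypothesis excludes the traveling waves themselves, because they have resonance islands. The other results assume that $F$ is a polynomial in $p$, which leads to the dispersionless Lax reduction of the chain \cite{kozlov,B1}. Degrees up to four are settled in \cite{B1,B2}. Bialy and Mironov \cite{BM} treat all degrees when $F_p$ has a single real root and factorizes continuously. These arguments use a finite system of Riemann invariants, which a general integral does not provide.

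We work instead with the usual assumptions of the theory of Liouville integrability. An integral $F$ is \emph{proper} if $|F|\to\infty$ as $|p|\to\infty$. It is \emph{non-degenerate} if, for each $t$, it is a Morse function of $(x,p)$. Our main result is the following.

\begin{theorem}\label{main}
Let $u$ be a real-analytic function on $\T^2$. Suppose that $H=p^2/2+u(t,x)$ has a proper non-degenerate real-analytic first integral. Then $u$ is a traveling wave.
\end{theorem}

Conversely, every analytic traveling wave with a Morse profile $V$ has such an integral. Our second result shows that neither non-degeneracy nor analyticity of the integral can be omitted.

\begin{theorem}\label{sharp}
There are real-analytic potentials on $\T^2$ which are not traveling waves and have
\begin{enumerate}
\item[(a)] a proper real-analytic first integral;
\item[(b)] a proper non-degenerate $C^\infty$ first integral.
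\end{enumerate}
\end{theorem}

\noindent\emph{Remarks.}

1. Theorem \ref{main} assumes nothing about the number of resonances, the shape of the islands, or the zeros of $F_p$. All of this is determined in the proof.

2. The potentials of Theorem \ref{sharp} are nonlinear superpositions of two traveling waves. They give periodic solutions of the Benney chain governed by a strictly hyperbolic $2$ by $2$ system. In case (a) the profile of the waves is an elliptic function with quartic extrema.

3. We do not classify the degenerate analytic examples, and we do not know whether properness is needed in Theorem \ref{main}.

\medskip

The proof of Theorem \ref{main} has three steps. In Section 2 we show that there is at most one resonance zone. In Sections 3 and 4 we continue the invariant tori to complex momenta, descending level by level to the bottom of the zone. In Section 5 a reflection argument for harmonic functions shows that $u$ is a traveling wave. Theorem \ref{sharp} is proved in Sections 6 and 7.

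Several tools are borrowed. Our complex tori solve a complex Burgers equation, as limit shapes do in \cite{KO}. The identity \eqref{LL} is the monotonicity identity of mean field games \cite{LL}, and the estimate in Lemma \ref{bounds} is of Bernstein type. Filling a complexified phase space by holomorphic curves is an idea from twistor theory \cite{LM}, and in \cite{BM} the Beltrami equation is applied to complex Riemann invariants. Section 6 combines the description of Benney reductions by conformal maps \cite{GT} with a Riemann--Hilbert form of the hodograph method \cite{tsarev,krichever}.

\section{Invariant graphs and resonances}

In Sections 2--5, $u$ and $F$ are as in Theorem \ref{main}. We write $y=(t,x)$, denote by $\pi$ the projection to $\T^2$, and by $\langle\cdot\rangle$ the mean over $\T^2$. The lines $y=\mathrm{const}$ are called \emph{fibres}. Since $F$ is proper, it is not constant on any fibre. The set $F_x=F_p=0$ is a locally finite union of periodic orbits, which we call \emph{critical}.

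We use two facts of Aubry--Mather theory \cite{bangert,mather,moser}.

\begin{enumerate}
\item[(A)] For every $\omega\in\R$, the recurrent action-minimizing orbits with rotation number $\omega$ form a non-empty compact set $M_\omega$. It is a Lipschitz graph over its projection. For rational $\omega$ it consists of the periodic minimizing orbits. For irrational $\omega$ each of its orbits is dense in it.
\item[(B)] A continuous invariant graph $p=Q(t,x)$ consists of minimizing orbits with one rotation number $\omega$, and it contains $M_\omega$. The difference $Q-\omega$ is bounded in terms of $u$ only, and graphs with bounded $\omega$ are uniformly Lipschitz. Graphs with different rotation numbers are disjoint and are ordered by these numbers.
\end{enumerate}

\begin{lemma}\label{real}
There is a set $\mathcal R\subset\mathbb Q$, discrete in $\R$, with the following properties.
\begin{enumerate}
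\item[(a)] For $\omega\notin\mathcal R$ there is an analytic invariant graph $Q_\omega$ with rotation number $\omega$. It depends continuously on $\omega$, and on it $F$ is constant and $F_p\ne0$.
\item[(b)] For $c\in\mathcal R$ the one-sided limits $Q_{c-}\le Q_{c+}$ lie in one level $F=f_c$ and contain the same non-empty set of critical orbits. These are saddles with $F_{pp}\neq0$. Just above $Q_{c+}$ and just below $Q_{c-}$, the function $F-f_c$ has the sign of $F_{pp}$ on these orbits.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\omega$ be irrational. Then $F$ is constant on $M_\omega$. In the cylinder $t=0$ a level of $F$ has finitely many components, which are permuted by the period map. A component containing critical points is a finite union of points and arcs, and its recurrent points are periodic. So $M_\omega$ meets a regular circle. A power of the period map preserves this circle and the measure $dl/|\nabla F|$ on it. It is therefore conjugate to a rotation, necessarily irrational, and the circle lies in $M_\omega$. By (A) the circle goes once around the cylinder and has no vertical tangents. Thus $M_\omega$ is an analytic graph $Q_\omega$ on which $F_p\ne0$.

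For any real $c$ let $Q_{c\pm}$ be the one-sided limits of these graphs. They are Lipschitz invariant graphs with rotation number $c$, and $F$ is constant on each. Suppose that one of them contains no critical orbit. Then $F_p\neq0$ on it, so the neighbouring levels on both sides are invariant graphs. They are disjoint, and by (B) their rotation numbers are strictly monotone. Hence $Q_{c-}=Q_{c+}$, which gives (a).

Let $\mathcal R$ be the set of remaining $c$. It is rational and discrete because critical orbits are periodic and locally finite. For $c\in\mathcal R$, a critical orbit on one of the graphs $Q_{c\pm}$ belongs to $M_c$, so it lies on both. It is a saddle, since it is not isolated in its level. Near it, the regular level curves $Q_\omega$ with $\omega\downarrow c$ lie in one of the four sectors of the saddle and converge to its boundary. This boundary is then a Lipschitz graph, so the upward vertical direction is interior to the sector. The same applies to $\omega\uparrow c$ and the downward direction. This proves (b).
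\end{proof}

We call the points $c\in\mathcal R$ \emph{resonances}, and the sets $Z_c=\{Q_{c-}\le p\le Q_{c+}\}$ \emph{zones}. The components of the complement of the zones are called \emph{bands}. Each band is filled by the graphs $Q_\omega$, and the value $f$ of $F$ is an analytic parameter for them.

The form $p\,dx-H\,dt$ is closed on every invariant surface. On an invariant graph $Q$ its class is $P\,dx-E\,dt$, where
\begin{equation}\label{PE}
P=\langle Q\rangle,\qquad E=\langle Q^2/2+u\rangle .
\end{equation}
Put $K_c=E-cP$. If $\ell$ is a closed curve on the graph, along which $t$ increases by $T$ and $x$ by $cT$, then
\begin{equation}\label{action}
K_c=-\frac1T\oint_\ell p\,dx-H\,dt .
\end{equation}
In a band, $\partial_fQ=1/F_p$ is an invariant density of the flow $\dot x=Q$. Hence
\begin{equation}\label{Kprime}
\frac{dK_c}{df}=(\omega-c)\langle\partial_fQ\rangle=(\omega-c)\Big\langle\frac1{F_p}\Big\rangle .
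\end{equation}

\begin{theorem}\label{one}
There is at most one resonance.
\end{theorem}

\begin{proof}
We first note two properties of $K_c$ for $c\in\mathcal R$.

(i) \emph{The functions $K_c(f)$ of the two bands adjacent to $Z_c$ have the same analytic germ at $f_c$.} Take a critical orbit $\gamma\subset Q_{c\pm}$ and shift its projection slightly in $x$. Over the shifted curve, the level $f_c$ has two sheets near $\gamma$, namely $Q_{c+}$ and $Q_{c-}$, and $F_p\ne0$ on them. Lift the curve to the nearby levels and apply \eqref{action}. This continues both functions analytically through $f_c$. When $f$ has passed to the other side of $f_c$, the two lifts bound an annulus in the level $f$, which folds near $\gamma$. By Stokes' theorem the two continuations coincide.

(ii) \emph{If a band ends at a resonance $c'\ne c$, then $|dK_c/df|\to\infty$ at this end.} Indeed, on the limit graph $|F_p|$ is at most a constant times the distance to a critical orbit. So $1/|F_p|$ is not integrable there, and we apply Fatou's lemma to \eqref{Kprime}.

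Suppose now that $c'<c$ are consecutive resonances. Let $I$ be the interval of values of $F$ on the band between them, and $I'$ the interval for the band above $Z_c$. By Lemma \ref{real}(b), both intervals start at $f_c$ and go in the same direction. By (i), the two functions $K_c$ agree on $I\cap I'$. By (ii), $f_{c'}\notin I'$. Hence $I'\subset I$. Since $F$ is proper, the upper band is bounded, so it ends at another resonance. Repeating the argument, we get infinitely many consecutive bands on which $F$ takes values in $I$. This contradicts properness.
\end{proof}

\section{Complex invariant tori}

By a \emph{torus} we shall mean a smooth function $\cP=v+i\rho$ on $\T^2$, with $\rho>0$, which solves
\begin{equation}\label{burgers}
\cP_t+\cP\cP_x+u_x=0.
\end{equation}
We identify it with its graph. Fix a real number $c$, define $P$ and $E$ by \eqref{PE}, and put $K=E-cP$. Formula \eqref{action} remains valid.

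The graphs of a band extend holomorphically to complex values $\varphi$ of the parameter $f$. They become tori when $\im\varphi$ is small and has the sign of $F_p$. These tori fill the upper half of a complex neighbourhood, in the variable $p$, of each point of the band.

\begin{lemma}\label{tori}
\begin{enumerate}
\item[(a)] Distinct tori are disjoint, and
\begin{equation}\label{LL}
\big\langle(\rho_1+\rho_2)|\cP_1-\cP_2|^2\big\rangle=2\im\big[(K_1-K_2)\overline{(P_1-P_2)}\big].
\end{equation}
In particular a torus is determined by $K$.
\item[(b)] The values of $K$ form an open set. On it the torus $\cP_K$ depends holomorphically on $K$, and $\partial_K\cP_K$ has no zeros.
\item[(c)] The tori with values in a given compact subset of the upper half-plane form a compact set in $C^\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $M$ be a smooth function on $\T^2$ with $\im M>0$. The form $dx-M\,dt$ defines a complex structure on $\T^2$. The equation $a_t+(Ma)_x=0$ means that $a(dx-M\,dt)$ is a holomorphic differential. So its solutions form a complex line, and a non-zero solution has no zeros. Riemann's bilinear relation reads
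$$
\langle|a|^2\im M\rangle=\im\big[\langle Ma\rangle\overline{\langle a\rangle}\big].
$$
Taking $a=\cP_1-\cP_2$ and $M=(\cP_1+\cP_2)/2$, we get (a).

For (b) take $M=\cP$. The linearization $a\mapsto a_t+(\cP a)_x$ is the operator $\bar\partial$ on $(1,0)$-forms, so it maps onto the functions of zero mean. On its kernel, the variation $\langle\cP a\rangle-c\langle a\rangle$ of $K$ does not vanish, by the bilinear relation. The implicit function theorem in H\"older spaces gives (b).

In (c), equation \eqref{burgers} is a uniformly elliptic Beltrami equation with a bounded right-hand side. This gives a uniform H\"older estimate \cite{AIM}, and Schauder estimates give the rest.
\end{proof}

The next lemma shows that tori can degenerate only by approaching the real phase space. Put $m=\langle\rho\rangle$ and $\omega=\langle\rho v\rangle/m$.

\begin{lemma}\label{bounds}
\begin{enumerate}
\item[(a)] There is $m_0$ such that every $P$ with $\im P\ge m_0$ is the mean of a torus, and this torus satisfies $\cP=P+O(1/\im P)$.
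\item[(b)] Every torus satisfies $|\rho-m|\le C$ and $|v-\omega|\le C(1+|\omega|)^{1/2}$, where $C$ depends only on $u$.
\end{enumerate}
Consequently, a family of tori which is bounded at one point is uniformly bounded, and $\sup|\cP|=O(1+|K|^{1/2})$.
\end{lemma}

\begin{proof}
(a) For $\cP=P+q$ with $\langle q\rangle=0$, it suffices to solve
$$
q=-(\partial_t+P\partial_x)^{-1}\partial_x\,(u+q^2/2).
$$
The Fourier multiplier here is bounded by $1/\im P$. For large $\im P$ the contraction principle in the algebra $H^3(\T^2)$ gives a solution $q=O(1/\im P)$, holomorphic in $P$. We choose $m_0$ so that $|q|\le1$.

(b) By Rouch\'e's theorem the tori of (a) cover the region $\im p\ge m_0+2$. Every other torus is disjoint from them, so it has $\rho<m_0+2$. This proves the first estimate.

For the second, define $s$ on the universal cover by $ds=\rho\,dx-\rho v\,dt$. The function $Y=x-\omega t-s/m$ is doubly periodic, and its oscillation is bounded in terms of $u$. Indeed, $Y_x=1-\rho/m\le1$, and
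$$
\frac{d^2}{dt^2}\int_0^1Y\,dx=\frac1m\frac d{dt}\int_0^1\rho v\,dx=-\frac1m\int_0^1\rho u_x\,dx .
$$
Choose the additive constant in $s$ so that $1\le Y\le C$.

Use $(t,s)$ as coordinates, and denote by a dot the derivative in $t$ at fixed $s$. Then
$$
\dot x=v,\qquad \dot\rho=-\rho v_x,\qquad \dot v=\rho\rho_x-u_x,\qquad \rho^4x_{ss}=-\rho\rho_x .
$$
So the operator $L=\partial_t^2+\rho^4\partial_s^2$ satisfies $LY=Lx=-u_x$. Differentiating this in $t$, we get
$$
Lv=-4v_x\,\rho\rho_x-u_{xt}-vu_{xx}.
$$
Consider a maximum point of $v+Y^2/2$, and put $a=v-\omega=\dot Y$. At this point $v_x=Y(\rho/m-1)$ and $\rho\rho_x=u_x-Ya$. Therefore
$$
0\ge L(v+Y^2/2)\ge4Y(\rho/m-1)(Ya-u_x)-u_{xt}-vu_{xx}-Yu_x+a^2 .
$$
If $a\ge\max|u_x|$, then $Ya-u_x\ge0$, and $\rho/m-1\ge-1$ gives $a^2\le C(1+a+|\omega|)$. So $a\le C(1+|\omega|)^{1/2}$ at the maximum point, and hence everywhere with a larger $C$. The lower bound follows by the symmetry $(x,p)\mapsto(-x,-p)$.

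The last assertions follow from (b) and $K=\langle(\cP-c)^2/2+u\rangle-c^2/2$.
\end{proof}

\section{Descent into the resonance zone}

In this section we assume that there is one resonance $c$. Changing the sign of $F$ if necessary, we have $F>f_c$ in both bands. So $F\to+\infty$ as $|p|\to\infty$.

Let $O_f$ be the union of the unbounded components of $\{F>f\}$, and let $R_f$ be its complement. The set $R_f$ is compact and invariant, and it is non-empty exactly for $f\ge\min F$. We have $F=f$ on $\partial R_f$, $R_f=\bigcap_{f'>f}R_{f'}$, and $R_{f_c}=Z_c$. Below, $F$ also denotes its holomorphic extension near the real phase space.

We say that a level $f\ge\min F$ is \emph{good} if the following two conditions hold.

\begin{enumerate}
\item[(G1)] Every non-empty fibre of $R_f$ is a segment $[q_f^-,q_f^+]$, possibly a point. Near $\partial R_f$ the set $R_f$ coincides with $\{F\le f\}$. At each point of $\partial R_f$, either $F_p\ne0$ or $F_{pp}>0$.
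\item[(G2)] There are a neighbourhood $\cU$ of $\pi(R_f)$, a disc $D$ centred at $f$, and holomorphic families of tori $\cP^\pm_\varphi$, where $\varphi\in D^\pm=D\cap\{\pm\im\varphi>0\}$, such that $F(\cP^\pm_\varphi)=\varphi$ on $\cU$ and
$$
\cP^\pm_\varphi(y)\to q_f^\pm(y_0)\quad\text{as }\varphi\to f,\ y\to y_0\in\pi(R_f).
$$
\end{enumerate}

The levels $f>f_c$ are good, with $\cU=\T^2$. The main step of the paper is the following.

\begin{theorem}\label{descent}
Every level $f\ge\min F$ is good, and every point of the phase space lies on one of the sets $\partial R_f$.
\end{theorem}

We need two lemmas.

\begin{lemma}\label{good}
Let $f$ be good.
\begin{enumerate}
\item[(a)] All $f'\in[\min F,f)$ close to $f$ are good, and $\bigcup_{f'<f}R_{f'}=R_f\setminus\partial R_f$.
\item[(b)] If tori $\cP_n$ pass through points converging to a point of $\partial R_f$, then $\rho_n\to0$ uniformly on $\pi(R_f)$.
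\end{enumerate}
\end{lemma}

\begin{proof}
Take a small neighbourhood $\mathcal C$ of $\partial R_f$. By (G1), $F<f$ on $R_f\cap\partial\mathcal C$, and $F$ has no local maxima along the fibres in $\mathcal C$. So for $f'<f$ close to $f$, the set $R_{f'}$ is obtained from $R_f$ by removing the points of $\mathcal C$ where $F>f'$. This only shortens each segment from its ends, or deletes it. We get (G1) for $f'$ and the formula in (a).

Near a point $X\in\partial R_f$, either $F$ is a coordinate on the fibres, or $F=r(y)+w^2$ with a real-analytic coordinate $w$ on the fibres. In both cases, for non-real $\varphi$, the equation $F=\varphi$ has at most one root near $X$ with $\im p>0$. By (G2), this root is the value of $\cP^+_\varphi$ or $\cP^-_\varphi$, according to the sign of $\im\varphi$. These local forms show that the same families satisfy (G2) for $f'$.

In (b), let $X_n\to X$ be the given points and $\varphi_n=F(X_n)$. By Lemma \ref{tori}(b), an arbitrarily small change of $\cP_n$ makes $\varphi_n$ non-real. Then $X_n$ lies on $\cP^\pm_{\varphi_n}$, so $\cP_n=\cP^\pm_{\varphi_n}$ by Lemma \ref{tori}(a). Now (G2) gives the claim.
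\end{proof}

The second lemma says that the complex tori prevent degenerate vertical tangencies of the real ones.

\begin{lemma}\label{fold}
Let $X=(t_0,x_0,p_0)$ be a real point at which $F=f$, $F_p=0$ and $F_x\ne0$. Assume that $F>f$ on the fibre just above $X$. Suppose that there are tori $\cP_\varphi$, $\varphi\in D^+$, such that $F(\cP_\varphi)=\varphi$ on a fixed neighbourhood of $(t_0,x_0)$ and $\cP_\varphi(t_0,x_0)\to p_0$ as $\varphi\to f$. Then $F_{pp}(X)>0$.
\end{lemma}

\begin{proof}
Consider complex solutions $x(t)$ of $\ddot x=-u_x(t,x)$ close to the orbit of $X$, for real $t$ with $|t-t_0|\le\tau$. Since $F_x\ne0$, those in the level $F=\varphi$ are parametrized by $s=\dot x(t_0)-p_0$. The function $x(t,s,\varphi)$ is analytic, and real for real arguments. At $s=0$, $\varphi=f$ we have $x_s(t_0)=0$ and $\dot x_s(t_0)=1$. So $\pm x_s(t_0\pm\tau)>0$ there if $\tau$ is small.

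The function $b(t)=\im x(t,s,\varphi)$ solves a linear equation $\ddot b+k(t)b=0$ with bounded $k$. For small $\tau$ it therefore has at most one zero, unless it vanishes identically. Fix a small square $S$ centred at $s=0$, then take $\varphi\in D^+$ very close to $f$, and put
$$
W=\{s\in S:\ b(t_0-\tau)<0<b(t_0+\tau)\}.
$$
The functions $\pm b(t_0\pm\tau)$ increase with $\im s$ and are positive near the top side of $S$. Hence $W$ is connected.

For $s\in W$ the function $b$ has a single zero, and $\dot b>0$ there. At this moment the solution passes through a point $\Xi(s)=(t,x,p)$ with real $(t,x)$ and $\im p>0$. This point depends continuously on $s$.

The set of $s\in W$ for which $\Xi(s)$ lies on $\cP_\varphi$ is closed in $W$. It contains $\cP_\varphi(t_0,x_0)-p_0$. It is also open. Indeed, the points of $\cP_\varphi$ near $\Xi(s)$ lie in the level $\varphi$, so they have the form $\Xi(s')$. The resulting map $(t,x)\mapsto s'$ is continuous and injective, hence open. Thus $\Xi(W)\subset\cP_\varphi$.

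Every root of $F=\varphi$ on the fibre of $X$, near $p_0$ and with $\im p>0$, belongs to $\Xi(W)$. Since $\cP_\varphi$ is a graph, there is only one such root. On this fibre $F-f\sim a(p-p_0)^n$ with $a>0$ and $n\ge2$. If $n\ge3$ and $\varphi-f$ is purely imaginary, there are at least two such roots. So $n=2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{descent}]
By Lemma \ref{good}(a), it is enough to show that a level $f_1\in[\min F,f_c]$ is good if all higher levels are good. Write $R=R_{f_1}$ and $O=O_{f_1}$.

\emph{Step 1. The shape of $R$.} Let $X\in O$, and let $f>f_1$ be the least level with $X\in R_f$. By Lemma \ref{good}(a), $X\in\partial R_f$. The same argument will give the last assertion of the theorem. By (G1), $F$ has no local maxima along the fibres in $O$.

The fibres of $R$ are intersections of nested segments, so they are segments $[q^-,q^+]$. Above $q^+$ we have $F_p>0$, and below $q^-$ we have $F_p<0$. The boundary $\partial R$ consists of the endpoints $q^\pm$. Indeed, every point of $O$ is the end of a vertical ray contained in $O$. If an interior point of a segment were a limit of points of $O$, then $\partial R$ would contain a vertical interval. This is impossible, since $F$ is not constant on a fibre.

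\emph{Step 2. Condition} (G2). We construct $\cP^+_\varphi$; the family $\cP^-_\varphi$ is symmetric.

Fix $\delta>0$ such that $F$ is holomorphic in $p$ on a closed rectangle containing the $2\delta$-neighbourhoods of all fibres of $R_{f_1+1}$. Fix also $y_*\in\pi(R)$. Choose $\epsilon\in(0,1)$ with two properties. First, in each of these rectangles, a connected set on which $|F-f_1|\le\epsilon$ has diameter less than $\delta$. This holds for small $\epsilon$ by compactness, since $F$ is not constant on any fibre. Second, in the rectangle over $y_*$ the function $F$ has no critical values with $0<|\varphi-f_1|<\epsilon$.

Let $D$ be the disc of radius $\epsilon$ centred at $f_1$, let $f_2=f_1+\epsilon/2$, and let $\cU$ be the interior of $\pi(R_{f_2})$. It contains $\pi(R)$. The good level $f_2$ provides tori $\cP^+_\varphi$ for $\varphi\in D^+$ near $f_2$. We claim that this family can be continued along any path in $D^+$, keeping the identity $F(\cP^+_\varphi)=\varphi$ on $\cU$.

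By the first property of $\epsilon$, as long as the continuation exists, its values over $\cU$ stay within $\delta$ of their initial values. So they remain in the domain of $F$. The functions $K\mapsto F(\cP_K(y),y)$, $y\in\cU$, are holomorphic near the path. They coincide at its beginning, hence along it. Their common value is a local coordinate, by the second property of $\epsilon$ and Lemma \ref{tori}(b). Thus the continuation can always be prolonged a little.

Now let $\varphi_n\to\varphi_*\in D^+$ along the path. The corresponding tori are bounded at $y_*$, so they are uniformly bounded by Lemma \ref{bounds}. Suppose that they accumulate at a real point $X$. This point does not lie over $\cU$, because $\varphi_*$ is not real. So $X\in O$, and by Step 1 it lies on $\partial R_f$ for a good $f>f_1$. Lemma \ref{good}(b) gives $\rho_n(y_*)\to0$ along a subsequence, which again contradicts $\varphi_*\notin\R$. Hence the tori stay in a compact part of the upper half-plane. By Lemma \ref{tori}(c) they have a limit torus, and the continuation reaches $\varphi_*$. This proves the claim.

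Since $D^+$ is simply connected, we obtain a holomorphic family on $D^+$. Let $y_0\in\pi(R)$. The set of limit points of $\cP^+_\varphi(y)$ as $(\varphi,y)\to(f_1,y_0)$ is connected and lies in the finite set $\{F(\cdot,y_0)=f_1\}$. So it is one point. On the fibre over $y_0$, the root $\cP^+_\varphi$ continues the real root $q_f^+$, $f_1<f\le f_2$. Hence this point is $q^+(y_0)$.

\emph{Step 3. Condition} (G1). Let $X\in\partial R$.

Suppose first that $X$ is a regular point of $F$. Near $X$ the set $\{F>f_1\}$ is connected and meets $O$, so it lies in $O$. Thus $R=\{F\le f_1\}$ near $X$. If $F_p(X)=0$, then $F_{pp}(X)>0$ by Step 2 and Lemma \ref{fold}, or its mirror image.

Suppose next that $X$ lies on a critical orbit $\gamma$. It cannot be a maximum, and for a minimum the assertion is clear. Let it be a saddle. At every point of $\gamma$, at least one of the two sectors where $F>f_1$ lies in $O$. If $F_{pp}<0$ somewhere on $\gamma$, then nearby fibres have local maxima of $F$ in each of these sectors, contrary to Step 1. Differentiating \eqref{cons} twice in $p$ gives
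$$
\frac d{dt}F_{pp}=-2F_{xp}
$$
along orbits. By non-degeneracy, $F_{pp}$ would therefore change sign at any of its zeros on $\gamma$. Hence $F_{pp}>0$ on $\gamma$, and the two sectors lie above and below $\gamma$.

It remains to show that both sectors lie in $O$. Assume, say, that the upper one does, so that $p=q^+$ along $\gamma$. Let $\gamma_0$ be a critical orbit on $Q_{c\pm}$. Both orbits lie in $Z_c$ and so have rotation number $c$. Let $x(t)$ and $x_0(t)$ be their lifted positions. Then the area
$$
a(t)=\int_{x_0(t)}^{x(t)}(q^+-q^-)\,dx
$$
is periodic, where empty fibres contribute zero. The set $R\subset Z_c$ is invariant, and its fibre over $x_0(t)$ is at most a point. So conservation of area gives
$$
\dot a=\int_{q^-}^{q^+}(\dot x-p)\,dp=\tfrac12(q^+-q^-)^2,
$$
evaluated at $x(t)$. Hence $q^-=q^+$ along $\gamma$, and the lower sector lies in $O$ too. This completes the proof.
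\end{proof}

\section{Traveling waves}

Let $c$ be the resonance, or $c=0$ if there is none. As before, $K=E-cP$.

\begin{lemma}\label{all}
Every non-real number is the value of $K$ on some torus.
\end{lemma}

\begin{proof}
The set of values is open. For the tori of Lemma \ref{bounds}(a) we have $K=(P-c)^2/2+O(1)$, so it meets both half-planes. We show that it is closed in $\C\setminus\R$.

Let $K_n\to K\notin\R$. The corresponding tori are uniformly bounded. By Lemma \ref{tori}(c) it suffices to check that they do not accumulate at a real point. Suppose they do, and pass to a subsequence. If there is no resonance, they are complexified graphs of the band, and $\rho_n\to0$ uniformly. If there is one, Theorem \ref{descent} and Lemma \ref{good}(b) show that $\rho_n\to0$ on the projection of a critical orbit where $F$ is minimal. This orbit has rotation number $c$. In both cases \eqref{action} gives, for a suitable closed curve,
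$$
\im K_n=\frac1T\oint\rho_n\,(v_n-\dot x)\,dt\to0 ,
$$
a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For a continuous real function $\chi$ on $\T^2$ put
$$
\eta(K)=\big\langle\chi\,(\rho_K-\rho_{\bar K})\big\rangle,\qquad\im K>0 .
$$
This function is harmonic, and it is $O(1+|K|^{1/2})$ by Lemma \ref{bounds}. By \eqref{LL}, for bounded $K$,
$$
\big\langle|\rho_K-\rho_{\bar K}|^3\big\rangle\le\big\langle(\rho_K+\rho_{\bar K})|\cP_K-\cP_{\bar K}|^2\big\rangle=O(\im K).
$$
So $\eta$ tends to zero at the real axis. By reflection and Liouville's theorem, $\eta=0$. Hence $\rho_K=\rho_{\bar K}$.

By Lemma \ref{bounds}(a) and Rouch\'e's theorem, tori exist also for $K$ in a real half-line $(-\infty,K_0)$, and $v_K\to c$ as $K\to-\infty$. The symmetry of $\rho_K$ shows that its normal derivative vanishes on this half-line. By the Cauchy--Riemann equations, $v_K$ does not depend on $K$ there. Thus $v_K\equiv c$. For such a torus, \eqref{burgers} becomes
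$$
\rho_t+c\rho_x=0,\qquad u_x=\rho\rho_x .
$$
Therefore $u=\rho^2/2+g(t)$, where $\rho$ is a function of $x-ct$.
\end{proof}

\section{Superposition of two traveling waves}

We turn to Theorem \ref{sharp}. Let $c_1=0$ and $c_2=d$, where $d$ is a large integer. For $j\in\{1,2\}$, the other index is denoted by $k$. Let $V$ be a non-constant $1$-periodic real-analytic function with $\max V=0$ and $\|V\|_{C^1}\le\delta$, where $\delta$ is small. The constants in $O(\cdot)$ do not depend on $\delta$ or $d$.

We use the following case of the Earle--Hamilton theorem \cite{EH}. A holomorphic map of a ball in a Banach space into a strictly smaller concentric ball has a unique fixed point, and this point depends holomorphically on parameters.

Let $\cH$ be the space of bounded holomorphic functions in $|\zeta|<3$. Put
$$
w(\zeta,r)=\zeta\,(1-2r/\zeta^2)^{1/2},\qquad I(\zeta)=\int_0^1w(\zeta,V(s))\,ds .
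$$
The function $I$ is odd and holomorphic off the segment $\sigma=\{\zeta^2/2\in[-\delta,0]\}$. We first construct the periods of the future invariant graphs, as functions of a parameter $z$.

\begin{lemma}\label{spectral}
Let $\kappa_1,\kappa_2\in\cH$ be even, with $\|\kappa_j-1\|<\delta$. Then there are
\begin{itemize}
\item maps $z_j(\zeta)=c_j+\zeta+\eta_j(\zeta)$, with $\eta_j=O(\delta)$ in $\cH$;
\item even functions $A_j=c_j+O(\delta/d)$ and $B_j=(\zeta^2-c_j^2)/2+O(\delta)$ in $\cH$;
\item functions $P(z)$, $E(z)$, holomorphic off $z_1(\sigma)\cup z_2(\sigma)$, with $P=z+O(1/z)$ and $E=z^2/2+O(1/z)$ at infinity,
\end{itemize}
such that, for $|\zeta|<5/2$ and $\zeta\notin\sigma$,
\begin{equation}\label{local}
P\circ z_j=\kappa_jI+A_j,\qquad (E-c_jP)\circ z_j=B_j .
\end{equation}
They depend holomorphically on $\kappa_1,\kappa_2$, and are real on the real axis if the $\kappa_j$ are.
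\end{lemma}

\begin{proof}
Let $\|\eta_j\|<\delta_0$, where $\delta_0$ is a small absolute constant and $\delta\ll\delta_0$. Put $\iota_j=\kappa_jI-\zeta$; this function is odd, and is $O(\delta)$ for $|\zeta|\geq1/2$. For $z$ outside the contour define
$$
G_j(z)=\frac1{2\pi i}\oint_{|\zeta'|=1}\frac{\iota_j(\zeta')\,dz_j(\zeta')}{z-z_j(\zeta')} .
$$
For $z=z_j(\zeta)$, the kernel differs from $d\zeta'/(\zeta-\zeta')$ by
$$
-d_{\zeta'}\log\frac{z_j(\zeta)-z_j(\zeta')}{\zeta-\zeta'},
$$
which is bounded and holomorphic in $|\zeta|<3$. Hence $G_j\circ z_j=\iota_j+T_j$ with $T_j=O(\delta)$ in $\cH$. This formula continues $G_j$ to the complement of $z_j(\sigma)$. Also $G_k\circ z_j=O(\delta/d)$, and $d\,G_k\circ z_j$ differs from a constant by $O(\delta/d)$.

Put $P=z+G_1+G_2$ and $E=z^2/2+c_1G_1+c_2G_2$. Then \eqref{local} holds with
$$
A_j=c_j+\eta_j+T_j+G_k\circ z_j,\qquad B_j=\tfrac12(\zeta+\eta_j)^2-\tfrac12c_j^2+(c_k-c_j)\,G_k\circ z_j .
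$$
Denote odd and even parts by superscripts $o$ and $e$. The functions $A_j$ and $B_j$ are even exactly when
$$
\eta_j^o=-(T_j+G_k\circ z_j)^o,\qquad
\eta_j^e=-\zeta^{-1}\big(\eta_j^o\eta_j^e+(c_k-c_j)(G_k\circ z_j)^o\big).
$$
The right-hand sides are holomorphic in $(\eta,\kappa)$, and their sum has norm at most $C\delta+\|\eta\|^2$. So there is a unique solution, and $\eta=O(\delta)$. Reality follows from uniqueness.

The second equation gives $\eta_j^e=O(\delta/d)$. If $\eta_j$ is odd, then so is $T_j$, by the symmetry of the kernel. Hence $T_j^e=O(\delta\|\eta_j^e\|)$. Taking even parts in the formula for $A_j$, we get $A_j=c_j+O(\delta/d)$.
\end{proof}

From now on the $\kappa_j$ are real. For small $r=(r_1,r_2)$ put
$$
w_j(\zeta)=w(\zeta,r_j),\qquad \Delta_j=\{w:|w^2+2r_j|<4\}.
$$
Let $\Omega$ be the Riemann sphere with the two sets $z_j(\{|\zeta|\le1\})$ removed. Glue the discs $\Delta_j$ to $\Omega$ by identifying $w_j(\zeta)$ with $z_j(\zeta)$ for $\zeta$ in the annulus $\mathcal A=\{1<|\zeta|<2\}$. We obtain a compact Riemann surface $\Sigma(r)$. Since $\zeta^2=w_j^2+2r_j$, every even function in $\cH$ is an even holomorphic function on $\Delta_j$.

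\begin{lemma}\label{cousin}
Let $|r_1|,|r_2|<\delta_0$, and let $\beta_1,\beta_2$ be bounded holomorphic functions on $\mathcal A$. There is a unique holomorphic function $G$ on $\Omega$, vanishing at infinity, such that
$$
G\circ z_j=\beta_j+\Psi_j\circ w_j
$$
with $\Psi_j$ holomorphic in $\Delta_j$. The linear map $\beta\mapsto(G,\Psi_1,\Psi_2)$ is uniformly bounded in the supremum norms and holomorphic in $r$.
\end{lemma}

\begin{proof}
The difference of two solutions is holomorphic on $\Sigma(r)$ and vanishes at infinity. This gives uniqueness.

For the coordinate $a=z_j$ or $a=w_j$, the Cauchy integral in $a$ splits a bounded holomorphic function on $\mathcal A$ as $\phi=\Pi_a^+\phi+\Pi_a^-\phi$. The first term extends inside, and the second extends outside and vanishes at infinity. Comparing kernels as in Lemma \ref{spectral}, we see that $\Pi_a^\pm$ differ from the Laurent projections by $O(\delta_0)$. Look for a solution in the form
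$$
G=\Pi^-_{z_1}\phi_1+\Pi^-_{z_2}\phi_2,\qquad\Psi_j=-\Pi^+_{w_j}\phi_j .
$$
The resulting equation for $(\phi_1,\phi_2)$ has the operator $\mathrm{Id}+O(\delta_0+1/d)$. This operator is invertible and holomorphic in $r$.
\end{proof}

Apply the lemma to $\beta_j=w_j-\zeta-\eta_j$ and put $p=z+G$. On $\Delta_j$ we have $p=c_j+w+\Psi_j(w)$. So $p$ is meromorphic on $\Sigma(r)$ with one simple pole, and is therefore a global coordinate. For real $r$ it respects complex conjugation. Define $U(r)$ by
$$
p=z-U(r)/z+O(z^{-2}).
$$
For $r=O(\delta)$, both $\beta_j$ and $\Psi_j$ are $O(\delta)$. Using $\oint\Psi_j(w_j)\,dw_j=0$, we find
\begin{equation}\label{U}
U=-\frac1{2\pi i}\sum_j\oint(\beta_j+\Psi_j\circ w_j)\,dz_j=r_1+r_2+O(\delta^2).
\end{equation}

Next we make $r$ depend on $(t,x)$. For $\theta\in\R^2$ put
$$
r_j=V(\theta_j),\qquad W_j(\zeta,\theta_j)=\kappa_j(\zeta)\int_0^{\theta_j}w(\zeta,V(s))\,ds .
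$$
The function $W_j-\theta_j\kappa_jI$ is periodic in $\theta_j$. On $\mathcal A$ it is $O(\delta)$, together with its $\theta_j$-derivative. For $\tau\in\R^2$, let $G$ and $\Psi_j$ now denote the solution given by Lemma \ref{cousin} for
$$
\beta_j=W_j-\theta_j\kappa_jI+\tau_j\kappa_jI .
$$
The data $\beta_j=\tau_jw_j$ have the solution $G=0$, $\Psi_j=-\tau_jw$, and $\kappa_jI-w_j=O(\delta)$. Hence
$$
(\Psi_1'(0),\Psi_2'(0))=-\tau+M(\theta)\tau+n(\theta),
$$
where $M$ and $n$ are real, analytic, periodic, and $O(\delta)$ in $C^1$. So the conditions $\Psi_j'(0)=0$ determine a periodic analytic function $\tau(\theta)$, which is $O(\delta)$ in $C^1$. The map $\theta\mapsto\theta-\tau(\theta)$ is a diffeomorphism commuting with integer translations. We define $\theta(t,x)$ and the potential by
$$
\theta_j-\tau_j(\theta)=x-c_jt,\qquad u(t,x)=U\big(V(\theta_1),V(\theta_2)\big).
$$
This potential is real-analytic on $\T^2$, and by \eqref{U}
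\begin{equation}\label{twowaves}
u=V(x)+V(x-dt)+O(\delta^2).
\end{equation}

\begin{lemma}\label{HJ}
The function $S=xP(z)-tE(z)+G$ satisfies $S_x=p$ and $S_t=-p^2/2-u$, where the derivatives are taken at fixed $z$.
\end{lemma}

\begin{proof}
By \eqref{local} and the definition of $\theta$, on $\mathcal A$ we have
$$
S\circ z_j=W_j(\zeta,\theta_j)+\widetilde\Psi_j(w_j),\qquad\widetilde\Psi_j=\Psi_j+(x-c_jt)A_j-tB_j .
$$
Here $\widetilde\Psi_j$ is holomorphic in $\Delta_j$. Also $\widetilde\Psi_j'(0)=0$, because $A_j$ and $B_j$ are even. If $\partial$ is $\partial_x$ or $\partial_t$, then
$$
\partial S=\kappa_jw_j\,\partial\theta_j+(\partial\widetilde\Psi_j)(w_j)-\frac{\widetilde\Psi_j'(w_j)}{w_j}\,\partial r_j .
$$
The right-hand side is holomorphic in $\Delta_j$. So $S_x$ and $S_t$ are meromorphic on $\Sigma(r)$, with poles only at infinity. There $S_x=z+O(1/z)$ and $S_t=-z^2/2+O(1/z)$. The functions $p$ and $-p^2/2-u$ have the same expansions, and Liouville's theorem completes the proof.
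\end{proof}

Thus $p_t+pp_x+u_x=0$ at fixed $z$. Equivalently, $z$ as a function of $(t,x,p)$ solves \eqref{cons}. On $\Delta_j$ put
$$
h_j=w_j^2/2+V(\theta_j).
$$
On the annulus $h_j=\zeta^2/2$ is a fixed function of $z$. By analytic continuation in $p$, it solves \eqref{cons} on all of $\Delta_j$.

Let $\lambda_j(r)$ be the value of $p$ at $w_j=0$, so that $\lambda_1<\lambda_2$. At this point \eqref{cons} becomes $(r_j)_t+\lambda_j(r)(r_j)_x=0$. The coefficients of the expansion of $z$ at $p=\infty$ are functions of $r$ and solve the Benney chain. This justifies Remark 2.

Now let $p$ be real. Put $Z_j=\{h_j\le0\}$ and $b_j=z_j(0)$. Extend $z$ to the real points of $\Delta_j$ by $z=b_j$ on $Z_j$, and by $z=z_j(\sgn(w_j)\sqrt{2h_j})$ elsewhere. We obtain a continuous proper first integral on the whole phase space. Outside $Z_1\cup Z_2$ it is analytic, with $z_p>0$.

\begin{proof}[Proof of Theorem \ref{sharp}(b)]
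Take $\kappa_j=1$ and $V=\varepsilon(\cos2\pi x-1)$ with $\varepsilon$ small. By \eqref{twowaves}, $u$ has non-zero Fourier coefficients at $e^{2\pi ix}$ and $e^{2\pi i(x-dt)}$. So it is not a traveling wave.

Put $F=-h_1$ near $Z_1$ and $F=h_2-1$ near $Z_2$. Extend $F$ to the three remaining regions as a smooth function of $z$ with non-zero derivative, unbounded as $z\to\pm\infty$. The critical points of $F$ are given by $w_j=0$, $V'(\theta_j)=0$. They are non-degenerate, since $(\theta_j,w_j)$ are coordinates for each $t$.
\end{proof}

\section{A profile which gives an analytic integral}

By Theorem \ref{main}, the integral just constructed cannot be analytic. The obstruction is the singularity, at one zone, of the action belonging to the other. We now choose $V$ and $\kappa_j$ so that a power of this action is regular.

Let $\operatorname{sl}$ be the lemniscatic sine, so that $\operatorname{sl}'^2=1-\operatorname{sl}^4$, and let $2\varpi$ be its real period. Put
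$$
V=-\varepsilon V_0,\qquad V_0(s)=\frac{4\operatorname{sl}^4(\varpi s)}{(1+\operatorname{sl}^4(\varpi s))^2}.
$$
The function $V_0$ is analytic and $1$-periodic. In one period it goes from $0$ to $1$ and back, and $|V_0'|=\mathrm{const}\cdot(V_0(1-V_0))^{3/4}$. So its values have the beta distribution with parameters $(\frac14,\frac14)$, and its moments are $(\frac14)_n/(\frac12)_n$.

Fix $\varepsilon$ small, with $\delta=\|V\|_{C^1}$. By \eqref{twowaves}, whose error term is uniform in $d$, the potential $u$ will not be a traveling wave.

For real $\zeta\neq0$ write $h=\zeta^2/2$ and $I(\zeta)=\sgn(\zeta)\,\mathcal I(h)$. The binomial series for $h>\varepsilon$, followed by analytic continuation to $h>0$, gives
$$
\mathcal I'(h)=\int_0^1\frac{ds}{\sqrt{2(h+\varepsilon V_0(s))}}=\frac1{\sqrt2}\,h^{-1/4}(h+\varepsilon)^{-1/4}.
$$
Therefore
$$
\mathcal I(h)=e+h^{3/4}\alpha(h),
$$
where $e>0$ and $\alpha$ is analytic and positive near $0$.

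\begin{proof}[Proof of Theorem \ref{sharp}(a)]
Put $K_j=E-c_jP$. By \eqref{local}, this function is analytic in $z$ near $b_j$, and it is there an analytic function of $h_j$ with positive derivative. So $K_1$ is an analytic first integral on $\{z<b_2\}$, and $K_2$ is one on $\{z>b_1\}$. These two open sets cover the phase space and meet in the band $b_1<z<b_2$.

In this band, near $Z_j$, formula \eqref{local} gives
$$
K_k=B_j+(-1)^jd\,A_j-d\,\kappa_j\,\mathcal I(h_j).
$$
We choose $\kappa_1,\kappa_2$ as a solution of
$$
\kappa_j=1+\frac1e\Big(\frac{B_j-B_j(0)}d+(-1)^j\big(A_j-A_j(0)\big)\Big).
$$
By Lemma \ref{spectral}, the right-hand side is even and holomorphic in $(\kappa_1,\kappa_2)$, and it differs from $1$ by $O(1/(ed))$. So for large $d$ there is a real solution with $\|\kappa_j-1\|<\delta$. With this choice,
$$
K_k=H_k-d\,\kappa_j\,\alpha(h_j)\,h_j^{3/4}
$$
for a constant $H_k$. Define $X_k=(H_k-K_k)^4$. In the band near $Z_j$ we then have
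\begin{equation}\label{cubic}
X_k=(d\,\kappa_j\,\alpha)^4\,h_j^3 ,
\end{equation}
which is analytic in $h_j$.

The orbit $w_j=0$, $V(\theta_j)=0$ lies on both boundary graphs of $Z_j$ and has rotation number $c_j$. By (B), the graphs of the band have $0<\omega<d$. By Lemma \ref{HJ} and analytic continuation in $z$, their periods \eqref{PE} are $P(z)$ and $E(z)$. As in \eqref{Kprime}, it follows that $dK_1/dz>0$ and $dK_2/dz<0$ in the band. Hence, in the band, $X_2=\Theta(X_1)$ for a decreasing analytic diffeomorphism $\Theta:(0,a_1)\to(0,a_2)$.

Near $X_j=a_j$ the variables $X_j$ and $h_j$ are related by an analytic diffeomorphism. So by \eqref{cubic}, $\Theta$ continues analytically through $a_1$, and $\Theta^{-1}$ continues analytically through $a_2$, each with a zero of order three. In this way $\Theta$ extends to a decreasing homeomorphism between slightly larger intervals.

Take half-lines $L_1$ and $L_2$, with coordinates $X_1$ and $X_2$, which begin at the left ends of these intervals. Glue them by $\Theta$. The result $M$ is homeomorphic to $\R$. Use $X_j$ as a chart on $L_j\setminus\{a_j\}$. These charts cover $M$, since $X_j=a_j$ is the point $X_k=0$, and they are analytically compatible. Thus $M$ is a real-analytic manifold, and by Grauert's theorem \cite{grauert} there is an analytic diffeomorphism $\mu:M\to\R$.

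Let $\Phi_j$ be the restriction of $\mu$ to $L_j$, as a function of $X_j$. It is analytic away from $a_j$. Near $a_1$ we have $\Phi_1=\Phi_2\circ\Theta$, and near $a_2$ we have $\Phi_2=\Phi_1\circ\Theta^{-1}$. So each $\Phi_j$ is analytic at $a_j$ too. Define
$$
F=\Phi_1(X_1)\ \text{ on }\{z<b_2\},\qquad F=\Phi_2(X_2)\ \text{ on }\{z>b_1\}.
$$
The two definitions agree in the band, so $F$ is a real-analytic first integral on $\T^2\times\R$. Finally, $X_1\to\infty$ as $p\to-\infty$, and $X_2\to\infty$ as $p\to+\infty$. These are the two ends of $M$, so $F$ is proper.
\end{proof}

\end{document}
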